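\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\G{\Gamma}
\def\s{\sigma}
\def\vp{\varphi}
\def\eps{\varepsilon}
\def\En{\mathcal E}
\def\one{\mathbf 1}
\def\st{\;|\;}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\osc}{osc}

\newtheorem{theor}{Theorem}
\newtheorem{corr}[theor]{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{df}[prop]{Definition}
\newtheorem{rmq}[prop]{Remark}

\title{The Haagerup property and relative property (T):\\
a counterexample from labelled partitions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\renewcommand\contentsname{Table of contents}
\maketitle

\begin{abstract}
We construct a finitely generated group which does not have the Haagerup
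property and in which no infinite subset has relative property (T). This answers
a question of Akemann and Walter. The group is a torsion-free, residually finite
permutational wreath product of $\Z$ by a free group. More generally, we
associate such a wreath product with every infinite connected graph of bounded
degree. We prove that it has the Haagerup property exactly when the graph is
recurrent, and we determine its subsets with relative property (T) in terms of
effective resistance. All the affine actions come from spaces with labelled
partitions.
\end{abstract}

\section{Introduction}

A countable group $G$ has the \emph{Haagerup property} if it admits a proper
isometric affine action on a Hilbert space (see \cite{CCJJV}). A subset $A$ of
$G$ has \emph{relative property (T)} if every sequence of positive definite
functions on $G$ which tends to $1$ pointwise tends to $1$ uniformly on $A$. Such
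a subset is bounded in every isometric affine action on a Hilbert space, so that
an infinite one rules out the Haagerup property. The basic example is the
subgroup $\Z^2$ of $\Z^2\rtimes SL_2(\Z)$. This paper is about the converse:

\begin{quote}
\emph{Does every group without the Haagerup property contain an infinite subset
with relative property (T)?}
\end{quote}

The question goes back to the 1981 paper of Akemann and Walter \cite{AW}, where
it is expressed with positive definite functions. The above formulation is due to
Cornulier \cite{Cor}, who calls the expected dichotomy the \emph{TH alternative}.
For connected Lie groups the alternative holds, and the obstruction can be taken
to be a closed non-compact subgroup \cite[Chapter 4]{CCJJV}. For discrete groups,
Cornulier showed in \cite{Cor} that \emph{subgroups} do not suffice, and Chifan
and Ioana \cite{CI} gave further examples among permutational wreath products;
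these groups do contain infinite \emph{subsets} with relative property (T). The
closest general result is due to Tessera \cite{Tes}: a group fails the Haagerup
property if, and only if, it has relative property (T) with respect to a sequence
of probability measures whose supports go to infinity. To our knowledge, it has
remained open whether these measures can be replaced by points. We show that they
cannot.

\begin{theor}\label{main}
There exists a torsion-free, residually finite group $G$, generated by four
elements, such that:
\begin{enumerate}
\item $G$ does not have the Haagerup property;
\item for every infinite subset $A$ of $G$, there is an isometric affine action
of $G$ on a Hilbert space for which $A\cdot 0$ is unbounded.
\end{enumerate}
In particular, no infinite subset of $G$ has relative property (T).
\end{theor}

The gap between the two properties is the image of a familiar gap in potential
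theory. For a connected graph with base vertex $o$, we denote by $R(v)$ the free
effective resistance between $o$ and $v$ (see Paragraph \ref{sub_energy}).

\begin{theor}\label{graphs}
Let $Z$ be an infinite connected graph of bounded degree. There exists a
transitive action of the free group $F$ of rank $3$ on a set $X$ such that the
group $G_Z=\Z\wr_X F$ satisfies the following.
\begin{enumerate}
\item $G_Z$ has the Haagerup property if, and only if, $Z$ is recurrent.
\item $G_Z$ has no infinite subset with relative property (T) if, and only if,
$R(v)\to+\infty$ when $v\to\infty$.
\item Let $p\geq1$. If $Z$ carries a function which tends to $+\infty$ and whose
gradient is in $\ell^p$, then $G_Z$ acts properly by affine isometries on
$\ell^p$.
\end{enumerate}
\end{theor}

On a tree, $R(v)$ is the distance from $o$ to $v$. Hence every transient tree of
bounded degree gives a counterexample. For $1\leq p\leq 2$, the existence of a
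proper isometric affine action on an $L^p$ space is equivalent to the Haagerup
property \cite{CDH}, and a barely transient tree gives a counterexample which
acts properly for all the other exponents:

\begin{corr}\label{lp}
There exists a finitely generated group without the Haagerup property, and
without infinite subsets with relative property (T), which acts properly by
affine isometries on $\ell^p$ for every $2<p<\infty$.
\end{corr}

Our actions are built with the \emph{spaces with labelled partitions} of Arnt
\cite{Arnt}, in which walls are replaced by scalar labelling functions. To make
an infinite direct sum act properly, Arnt multiplies the labelling functions of
each factor by a weight which tends to infinity \cite[\S 4.2]{Arnt}. Such weights
are not preserved when the factors are permuted, and for wreath products he uses
instead the walls of Cornulier, Stalder and Valette \cite{CSV}, which need a
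co-Haagerup assumption. Here we keep the weights and let them move with the
acting group. The index set $X$ is the total space of a graph of finite spaces
attached at single points, as are the trees of spaces of \cite[\S 6.1]{Arnt}. The
cost of moving a weight is then its Dirichlet energy on $Z$. It matters that the
labels are real numbers: a jump of height $1$ spread along $n$ edges of a tree
costs only $1/n$.

The second half of the argument shows that no action does essentially better. We
let part of $F$ act on the finite spaces through $SL_3(\Z)$, and we prove that a
positive definite function close to $1$ on the generators is uniformly close, on
the lamps, to a function of small energy (Proposition \ref{key}). The idea of
applying property (T) to the spectral measure of an abelian normal subgroup, when
only a quotient of the acting group has property (T), comes from Chifan and Ioana
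\cite{CI} and from Cornulier and Tessera \cite{CT}. The use of recurrence to
produce almost invariant vectors for lamplighter actions appears in work of
Juschenko, Nekrashevych and de la Salle \cite{JS,JNS}, and the ``if'' part of
Theorem \ref{graphs}, Statement 1, is in the same spirit. The new ingredient is
an orthogonality relation between the vertex spaces, which converts almost
invariance into an energy bound.

We define the groups and their labelled partitions in Section \ref{sec_lab}, and
we prove the energy bound in Section \ref{sec_pd}. The three results above are
proved in Section \ref{sec_ex}. We do not know whether there is a finitely
presented counterexample.

\tableofcontents

\section{Preliminaries}

All groups are countable and discrete. Positive definite functions are normalized
by $\vp(e)=1$.

\subsection{Haagerup property and property (T)}

We use the following characterisation (see \cite{AW} or
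\cite[Chapter 2]{CCJJV}): $G$ has the Haagerup property if, and only if, there is
a sequence of positive definite functions on $G$, each vanishing at infinity,
which tends to $1$ pointwise. An isometric affine action is given by a linear
isometric representation $\pi$ and a $1$-cocycle $b$, that is, a map such that
$b(gg')=\pi(g)b(g')+b(g)$. It is proper if $\|b(g)\|\to+\infty$ when
$g\to\infty$.

\begin{lem}\label{relT}
Let $G$ be a group.
\begin{enumerate}
\item If $A\subset G$ has relative property (T), then every $1$-cocycle of $G$
with values in a Hilbert space is bounded on $A$.
\item The class of subsets with relative property (T) contains the finite sets
and is stable under taking subsets, inverses, finite unions and finite products.
\end{enumerate}
\end{lem}

\begin{proof}
1. By Schoenberg's theorem, the functions $\exp(-\|b\|^2/n)$ are positive
definite. They tend to $1$ pointwise, and they do so uniformly on $A$ only if $b$
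is bounded on $A$.

2. Write $\vp(g)=\langle\pi(g)\xi,\xi\rangle$ with $\pi$ unitary and $\|\xi\|=1$.
The function $l(g)=\|\pi(g)\xi-\xi\|$ is symmetric and subadditive, and
$l^2/2\leq|1-\vp|\leq l$. The statement follows.
\end{proof}

Throughout the paper, $\G=SL_3(\Z)$. This group is generated by the elementary
matrix $\gamma_1=E_{12}(1)$ and the matrix $\gamma_2$ of a $3$-cycle, and it has
property (T) (see \cite{BHV}). Thus there is $\kappa>0$ such that, for every
vector $\zeta$ of a unitary representation of $\G$,
\begin{equation}\label{kazhdan}
\kappa\,\|\zeta-P\zeta\|\leq\max_{j=1,2}\|\gamma_j\zeta-\zeta\|,
\end{equation}
where $P$ is the orthogonal projection onto the invariant vectors.

\subsection{Labelled partitions}

We need the following special case of the structure introduced in \cite{Arnt},
which we state with indexed families.

\begin{df}
Let $I$ be a countable $G$-set. A family $(\lambda_i)_{i\in I}$ of functions
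$G\to\R$ is an \emph{equivariant family of labelling functions} if
$\lambda_{gi}(gg')=\lambda_i(g')$ for all $g,g'\in G$ and $i\in I$. Its
\emph{separation map} is
$$c(g,g')=\big(\lambda_i(g)-\lambda_i(g')\big)_{i\in I}\in\R^I .$$
\end{df}

\begin{lem}[see {\cite[Theorem 1]{Arnt}}]\label{cocycle}
Let $p\geq1$, and assume that $c(g,e)\in\ell^p(I)$ for all $g$ in a generating
set of $G$. Then $b(g)=c(g,e)$ is a $1$-cocycle for the permutation
representation of $G$ on $\ell^p(I)$.
\end{lem}

\begin{proof}
Let $\pi$ be the permutation action on $\R^I$. By equivariance,
$\pi(g)c(g',e)=c(gg',g)$, so $b(gg')=c(gg',g)+c(g,e)=\pi(g)b(g')+b(g)$ in
$\R^I$. It follows that $\{g\st b(g)\in\ell^p(I)\}$ is a subgroup, hence is all
of $G$.
\end{proof}

\subsection{Energy on graphs}\label{sub_energy}

Graphs are infinite, connected and locally finite, without loops or multiple
edges. Let $Z=(V,E)$ be a graph with base vertex $o$. We write $|v|$ for the
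distance from $o$ to $v$.

\begin{df}
For $h:V\to\C$ and $v\in V$, we set
$$\En_p(h)=\sum_{\{u,u'\}\in E}|h(u)-h(u')|^p,\qquad
R(v)=\sup\big\{|h(v)-h(o)|^2\st \En_2(h)\leq1\big\}.$$
The graph $Z$ is \emph{recurrent} if
$$\inf\{\En_2(h)\st h\text{ has finite support and }h(o)=1\}=0,$$
and \emph{transient} otherwise.
\end{df}

The number $R(v)$ is the free effective resistance between $o$ and $v$, and
recurrence in this sense is equivalent to recurrence of the simple random walk
(see \cite[Chapters 2 and 9]{LP}). By the Cauchy--Schwarz inequality along a
geodesic, $R(v)\leq|v|$. Notice also that $\En_2^{1/2}$ is a semi-norm which does
not increase under composition with a $1$-Lipschitz map.

\begin{lem}\label{energy}
\begin{enumerate}
\item If $Z$ is recurrent, there is $h:V\to\R_+$ which tends to $+\infty$ and
satisfies $\En_2(h)<\infty$.
\item If $R$ is unbounded on $U\subset V$, there is $h:V\to\R_+$ which is
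unbounded on $U$ and satisfies $\En_2(h)<\infty$.
\item If $Z$ is a tree, then $R(v)=|v|$.
\item Let $Z$ be a tree with $k_n$ vertices at distance $n$ from $o$, each of
which has $k_{n+1}/k_n$ children. If $\sum 1/k_n<\infty$, then $Z$ is transient.
\end{enumerate}
\end{lem}

\begin{proof}
1. Choose finitely supported $h_n$ with $h_n(o)=1$ and $\En_2(h_n)\leq4^{-n}$,
and set $h=\sum_{n\geq1}|1-h_n|$. The series converges because
$|1-h_n(v)|\leq2^{-n}|v|^{1/2}$. We have $\En_2(h)\leq1$, and $h\geq n$ outside
the supports of $h_1,\dots,h_n$.

2. Choose $v_n\in U$ and $h_n$ with $\En_2(h_n)\leq1$, $h_n(o)=0$ and
$|h_n(v_n)|\geq n2^n$. Then $h=\sum_{n\geq1}2^{-n}|h_n|$ converges for the same
reason, $\En_2(h)\leq1$ and $h(v_n)\geq n$.

3. For $v\neq o$, let $h_v(u)$ be the length of $[o,u]\cap[o,v]$ divided by
$|v|^{1/2}$. Then $\En_2(h_v)=1$, $h_v(o)=0$ and $h_v(v)^2=|v|$.

4. Let $h$ have finite support, and denote by $v^-$ the parent of $v$. Comparing
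the averages of $h$ on consecutive spheres, we get
$$|h(o)|\leq\sum_{n\geq1}\frac1{k_n}\sum_{|v|=n}|h(v)-h(v^-)|
\leq\Big(\sum_{n\geq1}\frac1{k_n}\Big)^{1/2}\En_2(h)^{1/2}.$$
Hence $Z$ is transient.
\end{proof}

\section{Labelled partitions on a wreath product}\label{sec_lab}

In this section we associate a group with a graph of finite $\G$-sets, and a
family of labelling functions with each function of finite energy on the graph.

\subsection{Graphs of finite $\G$-sets}

\begin{df}
A \emph{graph of finite $\G$-sets} over $Z=(V,E)$ consists of:
\begin{itemize}
\item a finite transitive $\G$-set $X_v$ for each $v\in V$;
\item an \emph{attaching point} $x_{\epsilon,v}\in X_v$ for each edge $\epsilon$
containing $v$, distinct edges having distinct attaching points.
\end{itemize}
Its \emph{total space} is the $\G$-set $X=\bigsqcup_{v\in V}X_v$, and
$\rho:X\to V$ is the natural projection. We denote by $\s$ the involution of $X$
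which exchanges $x_{\epsilon,u}$ and $x_{\epsilon,v}$ for every edge
$\epsilon=\{u,v\}$, and fixes all other points.
\end{df}

Let $F$ be the free group on $a_1,a_2,s$. We let $a_j$ act on $X$ as $\gamma_j$,
and $s$ as $\s$. This action is transitive since $Z$ is connected.

\begin{df}
Let $W$ be the group of finitely supported functions $X\to\Z$, on which $F$ acts
by $(tw)(x)=w(t^{-1}x)$. The \emph{group associated with} the graph of finite
$\G$-sets is
$$G=\Z\wr_XF=W\rtimes F,\qquad (w,t)(w',t')=(w+tw',tt').$$
\end{df}

We view $W$ and $F$ as subgroups of $G$, and we call the Dirac function
$\delta_x\in W$ the \emph{lamp} at $x$. Fix $x_*\in X_o$. The group $G$ is
torsion-free, and it is generated by
$$S=\{a_1,a_2,s,\delta_{x_*}\}.$$
We denote by $|t|$ the word length in $F$, and we set
$$N(w,t)=|t|+\|w\|_1+\max_{x\in\supp w}R(\rho(x)),$$
where the maximum is $0$ if $w=0$. Since the sets $X_v$ are finite, $N$ tends to
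$+\infty$ on $G$ if, and only if, $R$ tends to $+\infty$ on $V$.

\subsection{Labelled partitions with moving weights}

\begin{prop}\label{weights}
Let $p\geq1$ and let $h:V\to\R$ satisfy $\En_p(h)<\infty$. There is an isometric
affine action of $G$ on $\ell^p$ whose cocycle $b_h$ satisfies
\begin{equation}\label{lower}
\|b_h(w,t)\|_p^p\geq|t|+\|w\|_1+\sum_{x\in\supp w}|h(\rho(x))|^p
\end{equation}
for all $(w,t)\in G$. Moreover, $\|b_h\|_p^p\leq2+2\En_p(h)+2|h(o)|^p$ on $S$.
\end{prop}

\begin{proof}
Let $\mathcal H$ be the set of half-trees of the Cayley tree of $F$, two for each
edge; $G$ acts on $\mathcal H$ through $F$. The group $G$ also acts on
$X\times\Z$ by
$$(w,t)\cdot(x,k)=(tx,\,k+w(tx)).$$
We consider three families of labelling functions, indexed by $H\in\mathcal H$
and by two copies of $X\times\Z$:
\begin{align*}
\lambda_H(w,t)&=\one_{\{t\in H\}},\\
\lambda'_{x,k}(w,t)&=\one_{\{w(x)\geq k\}},\\
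\lambda''_{x,k}(w,t)&=h\big(\rho(t^{-1}x)\big)\,\one_{\{w(x)=k\}}.
\end{align*}
The quantities $w(x)-k$ and $t^{-1}x$ are unchanged when $(w,t)$ and $(x,k)$ are
translated by the same element of $G$. Hence the three families are equivariant.
Let $c$ be the separation map of their union, and set $b_h(g)=c(g,e)$.

The first two families contribute $2|t|$ and $\|w\|_1$ to $\|b_h(w,t)\|_p^p$. The
third one contributes $0$ for $a_1$ and $a_2$, which preserve each $X_v$. It
contributes $2|h(o)|^p$ for $\delta_{x_*}$, and
$$\sum_{x\in X}\big|h(\rho(\s x))-h(\rho(x))\big|^p=2\En_p(h)$$
for $s$. This gives the bound on $S$, and $b_h$ is a cocycle by Lemma
\ref{cocycle}. Finally, for $x\in\supp w$, we have
$\lambda''_{x,0}(w,t)-\lambda''_{x,0}(e)=-h(\rho(x))$, which gives
\eqref{lower}.
\end{proof}

\begin{cor}\label{positive}
\begin{enumerate}
\item If some $h:V\to\R$ tends to $+\infty$ and satisfies $\En_p(h)<\infty$, then
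$G$ acts properly on $\ell^p$. In particular, if $Z$ is recurrent, then $G$ has
the Haagerup property.
\item If $N$ is unbounded on $A\subset G$, then some $1$-cocycle of $G$ with
values in $\ell^2$ is unbounded on $A$.
\end{enumerate}
\end{cor}

\begin{proof}
1. By \eqref{lower}, a bound on $\|b_h(w,t)\|_p$ bounds $|t|$ and $\|w\|_1$, and
confines $\supp w$ to a fixed finite set. This leaves finitely many elements. For
the last assertion, use Lemma \ref{energy}.1.

2. If $|t|+\|w\|_1$ is unbounded on $A$, take $b_h$ with $h=0$. Otherwise, $R$ is
unbounded on $U=\bigcup_{(w,t)\in A}\rho(\supp w)$. Take $h$ as in Lemma
\ref{energy}.2 and apply \eqref{lower}.
\end{proof}

\begin{rmq}
When $Z$ is a tree, Statement 2 has a uniform version. Given $g=(w,t)\neq e$, let
$v$ be a vertex of $\rho(\supp w)$ farthest from $o$, and let $h=h_v$ be as in
the proof of Lemma \ref{energy}.3 (take $h=0$ if $w=0$ or $v=o$). Then
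$\|b_h\|_2\leq2$ on $S$ and $\|b_h(g)\|_2^2\geq N(g)$. Thus the positive definite
functions $\vp_g=\exp(-\|b_h\|_2^2/\sqrt{N(g)})$ tend to $1$ pointwise when
$g\to\infty$, while $\vp_g(g)\to0$.
\end{rmq}

\section{Positive definite functions on the lamps}\label{sec_pd}

We keep the notation of Section \ref{sec_lab}, and we now prove a converse to
Corollary \ref{positive}. It holds for all positive definite functions on $G$,
whether or not they come from the construction above.

\subsection{Spectral measures}

The dual of $W$ is the compact group $\widehat W=\mathbb T^X$. We denote by
$\chi_x:\widehat W\to\mathbb T$ the coordinate at $x$. The group $F$ acts on
$\widehat W$ so that $\chi_{tx}\circ t=\chi_x$. As on $X$, the action of
$\langle a_1,a_2\rangle$ factors through $\G$, and $s$ acts as an involution,
again denoted by $\s$. For measures, $\|\cdot\|$ is the total variation norm.

By Bochner's theorem, a positive definite function $\vp$ on $G$ determines a
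probability measure $\nu$ on $\widehat W$, its \emph{spectral measure}, such that
$$\vp(w)=\int\prod_{x\in X}\chi_x^{w(x)}\,d\nu\qquad\text{for }w\in W.$$

\begin{lem}\label{measures}
For every $\eps>0$, there is $\alpha>0$ with the following property. Let $\vp$ be
a positive definite function on $G$ with $|1-\vp|\leq\alpha$ on $S$, and let
$\nu$ be its spectral measure. Then there are positive measures $m\leq\mu$ on
$\widehat W$, of mass at most $1$, such that:
\begin{enumerate}
\item $\mu$ is $\G$-invariant and $m$ is $\s$-invariant;
\item $\|\nu-\mu\|\leq\eps$ and $\|\mu-m\|\leq\eps$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $\vp(g)=\langle\pi(g)\xi,\xi\rangle$. Then $\nu$ is the spectral measure of
the unit vector $\xi$ for the restriction of $\pi$ to $W$, and that of
$\pi(t)\xi$ is $t_*\nu$, for $t\in F$. Hence, for $t\in\{a_1,a_2,s\}$,
$$\|t_*\nu-\nu\|\leq2\|\pi(t)\xi-\xi\|\leq\eta,\qquad
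\text{where }\eta=2\sqrt{2\alpha}.$$

Let $\omega$ be a convex combination of all the measures $\gamma_*\nu$,
$\gamma\in\G$, with positive coefficients. It is quasi-invariant under $\G$, so
$\G$ acts unitarily on $L^2(\omega)$ by
$$\gamma f=(f\circ\gamma^{-1})\Big(\frac{d\gamma_*\omega}{d\omega}\Big)^{1/2},$$
and we have $|\gamma f|^2\omega=\gamma_*(|f|^2\omega)$. Consider the unit vector
$\zeta=(d\nu/d\omega)^{1/2}$. Since $(\sqrt y-\sqrt{y'})^2\leq|y-y'|$ for
$y,y'\geq0$, we have $\|\gamma_j\zeta-\zeta\|^2\leq\eta$ for $j=1,2$. Set
$\mu=|P\zeta|^2\omega$. This measure is $\G$-invariant and has mass at most $1$.
By the Cauchy--Schwarz inequality and \eqref{kazhdan},
$$\|\nu-\mu\|\leq2\|\zeta-P\zeta\|\leq\eta',\qquad
\text{where }\eta'=2\sqrt\eta/\kappa.$$

Finally, let $m=\min(\mu,\s_*\mu)$. It is $\s$-invariant because $\s$ is an
involution, and $\|\mu-m\|\leq\|\mu-\s_*\mu\|\leq2\eta'+\eta$. It remains to
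choose $\alpha$ so that $2\eta'+\eta\leq\eps$.
\end{proof}

\subsection{Independent subgraphs and the energy bound}

\begin{df}
Let $Z'=(V',E')$ be an infinite connected subgraph of $Z$ containing $o$. For
$v\in V'$, set
$$P_v=\{x_{\epsilon,v}\st\epsilon\in E',\ v\in\epsilon\}\subset X_v.$$
We say that $Z'$ is \emph{independent} if, for all distinct $u,v\in V'$, one of
the sets $P_u,P_v$ lies in a single orbit of the pointwise stabilizer in $\G$ of
the other. We denote by $\En_2'$ and $R'$ the energy and the resistance of the
graph $Z'$.
\end{df}

\begin{lem}\label{orth}
Let $Z'$ be independent, let $\mu$ be a finite positive $\G$-invariant measure on
$\widehat W$, and let $u,v\in V'$ be distinct. For $x,x'\in P_u$ and
$y,y'\in P_v$, the functions $\chi_x-\chi_{x'}$ and $\chi_y-\chi_{y'}$ are
orthogonal in $L^2(\mu)$.
\end{lem}

\begin{proof}
Up to exchanging $u$ and $v$, there is $\gamma\in\G$ which sends $x$ to $x'$ and
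fixes $y$ and $y'$. By invariance of $\mu$, the functions $\chi_x$ and
$\chi_{x'}$ have the same scalar product with $\chi_y-\chi_{y'}$.
\end{proof}

\begin{prop}\label{key}
Let $Z'$ be an independent subgraph of degree at most $D$. For every $\eps>0$,
there is $\alpha\in(0,\eps]$ such that, for every positive definite function
$\vp$ on $G$ with $|1-\vp|\leq\alpha$ on $S$, there is $h:V'\to\C$ satisfying
$$\En_2'(h)\leq8D\eps\qquad\text{and}\qquad
|\vp(\delta_x)-h(v)|\leq2\eps\ \text{ for all }v\in V',\ x\in X_v.$$
\end{prop}

\begin{proof}
Take $\alpha\leq\eps$ and $\nu,\mu,m$ as in Lemma \ref{measures}. We set
$$f(x)=\int\chi_x\,dm\quad(x\in X),\qquad
\osc(v)=\max_{x,x'\in P_v}|f(x)-f(x')|\quad(v\in V').$$
For each $v\in V'$, choose $y_v,y_v'\in P_v$ realizing this maximum, and define
$$h(v)=f(y_v),\qquad \Delta_v=\chi_{y_v}-\chi_{y_v'}.$$

Since $\G$ preserves $\mu$ and is transitive on $X_v$, the integral
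$\int\chi_x\,d\mu$ is the same for all $x\in X_v$. As
$\vp(\delta_x)=\int\chi_x\,d\nu$, we obtain, for $x\in X_v$,
$$|\vp(\delta_x)-h(v)|\leq\|\nu-\mu\|+\|\mu-m\|\leq2\eps.$$
For the same reason, $\int\Delta_v\,d\mu=0$.

Now write $\mu-m=\theta\mu$ with $0\leq\theta\leq1$. Then
$$\|\theta\|_{L^2(\mu)}^2\leq\int\theta\,d\mu\leq\eps\qquad\text{and}\qquad
\osc(v)=\Big|\int\Delta_v\,dm\Big|=|\langle\Delta_v,\theta\rangle_{L^2(\mu)}|.$$
By Lemma \ref{orth}, the functions $\Delta_v$ are pairwise orthogonal in
$L^2(\mu)$, and they have norm at most $2$. Bessel's inequality gives
$$\sum_{v\in V'}\osc(v)^2\leq4\eps.$$

Finally, let $\epsilon=\{u,v\}\in E'$. Since $m$ is $\s$-invariant, we have
$f(x_{\epsilon,u})=f(x_{\epsilon,v})$, and so $|h(u)-h(v)|\leq\osc(u)+\osc(v)$.
Summing the squares over $E'$, we get
$\En_2'(h)\leq2D\sum_{v}\osc(v)^2\leq8D\eps$.
\end{proof}

\begin{cor}\label{negative}
Let $Z'$ be an independent subgraph of bounded degree.
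\begin{enumerate}
\item If $G$ has the Haagerup property, then $Z'$ is recurrent.
\item For every $M\geq0$, the set
$L_M=\{\delta_x\st\rho(x)\in V',\ R'(\rho(x))\leq M\}$ has relative property (T)
in $G$.
\end{enumerate}
\end{cor}

\begin{proof}
Let $D$ bound the degree of $Z'$, let $0<\eps\leq1/12$, and let $\alpha$ be given
by Proposition \ref{key}.

1. Choose a positive definite function $\vp$ which vanishes at infinity and
satisfies $|1-\vp|\leq\alpha$ on $S$. Let $h$ be the associated function, and set
$h_0=\max(|h|-3\eps,0)$. The lamps are pairwise distinct elements of $G$, so
$|\vp(\delta_x)|\leq\eps$ for all but finitely many $x$. Hence $h_0$ has finite
support. Since $\delta_{x_*}\in S$, we have $|h(o)|\geq1-3\eps$, so
$h_0(o)\geq1/2$. Thus $\En_2'\big(h_0/h_0(o)\big)\leq32D\eps$. As $\eps$ is
arbitrarily small, $Z'$ is recurrent.

2. Let $\vp$ be any positive definite function with $|1-\vp|\leq\alpha$ on $S$,
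and let $h$ be the associated function. For $\delta_x\in L_M$ and $v=\rho(x)$,
$$|1-\vp(\delta_x)|\leq|1-h(o)|+|h(o)-h(v)|+2\eps\leq5\eps+\sqrt{8DM\eps}.$$
This bound does not depend on $x$ and tends to $0$ with $\eps$.
\end{proof}

\section{Construction of the groups}\label{sec_ex}

\subsection{Congruence quotients as vertex spaces}

Fix an integer $D\geq3$. Let $\G_0=\G$ and, for $i\geq1$, let $\G_i$ be the
kernel of $\G\to SL_3(\Z/D^i\Z)$. We set
$$X_i=\G/\G_i\qquad\text{and}\qquad Q_i=\G_{i-1}/\G_i\subset X_i.$$
The matrices $E_{12}(kD^{i-1})$, $0\leq k<D$, show that $Q_i$ has at least $D$
elements. From now on, our graphs have vertex set $\{1,2,\dots\}$ and base vertex
$o=1$, and the space at the vertex $i$ is $X_i$.

\begin{lem}\label{congruence}
If a subgraph $Z'$ satisfies $P_i\subset Q_i$ for each of its vertices $i$, then
it is independent.
\end{lem}

\begin{proof}
Let $j<i$. The group $\G_{i-1}$ lies in the normal subgroup $\G_j$, so it fixes
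$X_j$ pointwise. Moreover, it is transitive on $Q_i$.
\end{proof}

\subsection{Graphs of bounded degree}

\begin{proof}[Proof of Theorem \ref{graphs}]
Let $D\geq3$ bound the degree of $Z$. Enumerate the vertices, starting with $o$,
and choose all the attaching points at the vertex $i$ inside $Q_i$. Let $G_Z$ be
the associated group. By Lemma \ref{congruence}, the whole graph $Z'=Z$ is
independent. Statements 1 and 3 then follow from Corollaries \ref{positive}.1 and
\ref{negative}.1.

For Statement 2, we prove more precisely that \emph{a subset $A$ of $G_Z$ has
relative property (T) if, and only if, $N$ is bounded on $A$}. If $N$ is
unbounded on $A$, then $A$ does not have relative property (T), by Corollary
\ref{positive}.2 and Lemma \ref{relT}.1. Conversely, assume that $N\leq M$ on
$A$, with $M$ a positive integer. The set $B=\{e,a_1,a_2,s\}\cup L_M$ has
relative property (T) by Corollary \ref{negative}.2, and
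$A\subset(B\cup B^{-1})^M$. So $A$ has relative property (T) by Lemma
\ref{relT}.2.

Hence all subsets with relative property (T) are finite if, and only if, $N$
tends to $+\infty$, that is, if and only if $R$ tends to $+\infty$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{lp}]
Let $k_n$ be the largest power of $2$ which is at most $1+n\log^2(n+1)$. Then
$k_0=1$, and the ratios $k_{n+1}/k_n$ form a bounded sequence of positive
integers. Let $Z$ be the rooted tree in which each vertex at distance $n$ from
the root has $k_{n+1}/k_n$ children. By Lemma \ref{energy}, $Z$ is transient and
$R(v)=|v|$. The function $h(v)=\log(1+|v|)$ tends to $+\infty$, and
$$\En_p(h)\leq\sum_{n\geq1}k_nn^{-p}<\infty\qquad\text{for }p>2.$$
By Theorem \ref{graphs}, the group $G_Z$ has the required properties.
\end{proof}

\subsection{A residually finite example}

To obtain finite quotients, we use a larger tree, in which every point of the
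total space is an attaching point. Take $D=3$, and let $x_i\in Q_i$ be the
trivial coset. List the points of $X_1$, then those of $X_2\smallsetminus\{x_2\}$,
then those of $X_3\smallsetminus\{x_3\}$, and so on, as a sequence
$y_2,y_3,y_4,\dots$ Each of these sets is non-empty, so $\rho(y_i)<i$.

\begin{df}
Let $T$ be the graph with one edge $\{\rho(y_i),i\}$ for each $i\geq2$. We take
$y_i$ and $x_i$ as the attaching points of this edge, and we denote by $G$ the
associated group.
\end{df}

Each vertex $i\geq2$ has exactly one smaller neighbour, and each vertex $i$ has
degree $|X_i|$. Hence $T$ is a locally finite tree. The orbits of $\s$ are the
pairs $\{y_i,x_i\}$, $i\geq2$.

\begin{lem}\label{binary}
The tree $T$ contains an independent rooted binary subtree.
\end{lem}

\begin{proof}
For each $j$, choose two points of $Q_j\smallsetminus\{x_j\}$. They are of the
form $y_i,y_{i'}$, and we call $i,i'$ the preferred children of $j$. Let $T'$ be
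spanned by the vertices reached from $1$ by passing repeatedly to a preferred
child. It is a rooted binary tree. For a vertex $j$ of $T'$, the set $P_j$
consists of the two chosen points, together with $x_j$ if $j\neq1$. So
$P_j\subset Q_j$, and Lemma \ref{congruence} applies.
\end{proof}

\begin{lem}\label{rf}
The group $G$ is residually finite.
\end{lem}

\begin{proof}
Let $Y_n=X_1\sqcup\dots\sqcup X_n$. We define an involution $\s_n$ of $Y_n$ by
$\s_ny=\s y$ if $\s y\in Y_n$, and $\s_ny=y$ otherwise. We make $Y_n$ a finite
$F$-set by letting $a_j$ act as $\gamma_j$, and $s$ as $\s_n$.

We define $r:X\to Y_n$ as the identity on $Y_n$ and, by induction on $i>n$, by
$$r(\gamma x_i)=\gamma\,\s_n\,r(y_i)\qquad\text{for }\gamma\in\G.$$
This is well defined, because $\rho(y_i)<i$ and because the stabilizer $\G_i$ of
$x_i$ acts trivially on $Y_n$. The map $r$ is $\G$-equivariant. Moreover,
$r(x_i)=\s_nr(y_i)$ for every $i\geq2$: for $i>n$ this is the definition, and for
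$i\leq n$ both $x_i$ and $y_i$ lie in $Y_n$. Since $\s_n$ is an involution and
the pairs $\{y_i,x_i\}$ cover $X$, we get $r\circ\s=\s_n\circ r$. Thus $r$ is
$F$-equivariant.

Consequently, for every $k\geq2$, summing over the fibres of $r$ and reducing
modulo $k$ defines a homomorphism from $G$ to the finite group
$$(\Z/k\Z)^{Y_n}\rtimes\mathrm{Sym}(Y_n).$$
If $w\neq0$, then $(w,t)$ has a non-trivial image as soon as $\supp w\subset Y_n$
and $k>\|w\|_1$. If $w=0$ and $t\neq e$, then $(w,t)$ has a non-trivial image in
some finite quotient of the free group $F$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The group $G$ is torsion-free and generated by the four elements of $S$, and it
is residually finite by Lemma \ref{rf}.

The subtree given by Lemma \ref{binary} is independent and has degree at most
$3$. It is transient by Lemma \ref{energy}.4, with $k_n=2^n$. By Corollary
\ref{negative}.1, the group $G$ does not have the Haagerup property.

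Since $T$ is a locally finite tree, $R(v)=|v|$ tends to $+\infty$. Hence $N$ is
unbounded on every infinite subset $A$ of $G$. By Corollary \ref{positive}.2,
there is an isometric affine action of $G$ on $\ell^2$ for which $A\cdot0$ is
unbounded. By Lemma \ref{relT}.1, the set $A$ does not have relative property
(T).
\end{proof}

\end{document}
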